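# Truly Local Coloring Revisited: Who Answers Last?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a graph of maximum degree $\Delta$ can be $(\Delta+1)$-colored deterministically in $O(\Delta^{0.283}+\log^* n)$ rounds of the CONGEST model. The same bound holds for $(deg+1)$-list coloring with a color space of size $\mathrm{poly}(\Delta)$. The best published bound is $O(\sqrt\Delta+\log^* n)$, and Maus and Tonoyan asked whether $o(\sqrt\Delta)$ is possible. In our algorithm, a node fixes its color by answering binary questions, and it makes progress whenever a conflict with a neighbor would dictate its next answer. We arrange this to happen often, partly by scheduling and partly by a node-dependent change of coordinates over $\mathbb F_2[z]$. The change of coordinates gives part of the benefit of polynomially many time slots in polylogarithmically many rounds.

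## 1 Introduction

In the LOCAL model, the nodes of an $n$-node graph have unique $O(\log n)$-bit identifiers and exchange messages with their neighbors in synchronous rounds. CONGEST additionally limits messages to $O(\log n)$ bits. An algorithm is *truly local* if it takes $f(\Delta)+O(\log^* n)$ rounds, where $\Delta$ is the maximum degree. The second term is necessary [Lin92], so the question is how small $f$ can be. For maximal independent set, the answer is $\Theta(\Delta)$ [BEK14, BBH+21]. For $(\Delta+1)$-coloring it is open. It is also open for *$(deg+1)$-list coloring*, where node $v$ must choose from a list $L_v\subseteq\mathcal C$ that is longer than its degree.

Linial [Lin92] computed an $O(\Delta^2)$-coloring in $O(\log^* n)$ rounds, which gives $f(\Delta)=O(\Delta^2)$. Defective colorings reduced this to $O(\Delta)$ [BEK14]. Barenboim [Bar16] reached $\tilde O(\Delta^{3/4})$, and Fraigniaud, Heinrich and Kosowski [FHK16] reached $\tilde O(\sqrt\Delta)$. Later work removed the logarithmic factors [BEG18, MT20], ending with the $O(\sqrt\Delta)$ bound of Fuchs and Kuhn [FK26].

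The origin of the square root can be seen in the following result of Maus and Tonoyan.

**Theorem 1.1 ([MT20]).** *Given a proper $m$-coloring and an orientation of maximum outdegree $\beta$, lists of size $4e\beta^2(4\log\beta+\log\log|\mathcal C|+\log\log m+8)$ can be colored in two rounds of LOCAL.*

One splits the graph into $O(\Delta/\beta)$ parts of outdegree $\beta$ and colors the parts in turn. Lists have size about $\Delta$, so $\beta$ is at most about $\sqrt\Delta$, and there are about $\sqrt\Delta$ parts. Whether $f(\Delta)=o(\sqrt\Delta)$ is possible is the closing problem of [MT20], and it is raised again in [FK26]. The goal of this paper is a polynomial improvement.

### 1.1 Our Contribution

Throughout the paper, logarithms are binary, and
$$\tau=1-6/\sqrt{70}=0.28286\ldots$$
All algorithms are deterministic, and $\Delta$, $m$ and $\mathcal C$ are globally known.

**Theorem 1.2 (List Coloring with Little Slack).** *Fix $\varepsilon>0$ and $\mu\ge1$, and let $C=|\mathcal C|$ be sufficiently large. Suppose that the graph has a proper $m$-coloring with $m\le C^\mu$, and that every node $v$ has a list $L_v\subseteq\mathcal C$ with $|L_v|>C^\varepsilon\deg(v)$. Then a proper list coloring can be computed in $C^{\tau+\varepsilon}$ rounds. Each node broadcasts $O(\log C)$ bits in total.*

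Known reductions remove the slack factor $C^\varepsilon$.

**Theorem 1.3 ($(deg+1)$-List Coloring).** *For every fixed $\varepsilon>0$, $(deg+1)$-list coloring can be solved in $O(\Delta^{\tau+\varepsilon}\log|\mathcal C|+\log^* n)$ rounds with messages of $O(\log n+\log|\mathcal C|)$ bits. In particular, $(\Delta+1)$-coloring takes $O(\Delta^{0.283}+\log^* n)$ rounds in CONGEST.*

There are two further consequences.

- **Arbdefective coloring (Theorem 5.1).** A graph can be split into $p$ parts of outdegree $O(\Delta/p^{1-\varepsilon})$ in $O(p^{\tau+\varepsilon}+\log^* n)$ rounds. The result extends to lists.
- **Ruling sets.** A proper $C$-coloring yields a $(2,3)$-ruling set in $O(C^{1/3})$ rounds [SEW13]. Theorem 1.3 therefore gives one in $O(\Delta^{1/3}+\log^* n)$ rounds. This dependence on $\Delta$ is optimal [BBKO22].

### 1.2 Technical Overview

The proof has three ingredients: *forced questions*, *tags* and *twisting*.

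**Forced questions.** Let colors have $k\approx\log\Delta$ bits, which each node announces one at a time. A bit of $v$ is forced by a neighbor $u$ if only one of its values is compatible with a future conflict between them. A potential argument shows that $v$ can avoid almost $2^g$ neighbors if each of them would force $g$ of its bits. So on every edge we want *one* endpoint to have nearly $k$ forced bits.

If $u$ always speaks before $v$, then all bits of $v$ are forced, but a schedule that orders every pair of neighbors takes too long. A short pseudorandom schedule lets each endpoint speak second half of the time. This gives $g\approx k/2$, which is the familiar quadratic loss.

**Tags.** Before its color, each node chooses a $k$-bit tag, starting from the last bit. The endpoint with the larger tag is responsible for the edge. Suppose that the two tags share a prefix of length $j$. A conflict then requires $k+j$ bits to agree. The pseudorandom schedule forces half of them, so it suffices that the responsible endpoint is reliably second on $k-j$ of them. Close tags thus need little scheduling, and the time slot of each bit has to depend faithfully on only a small part of the tag. A flow argument chooses these parts. By itself, this approach stops at the exponent $1-1/\sqrt2$.

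**Twisting.** To go further, we let the tag determine *what* a node announces. We view most of the color as three truncated power series and apply a tag-dependent triangular transformation to them. For two nodes with the same color, the middle series of the node with the larger tag becomes a strictly causal function of what the two have announced. That node is effectively one step late, although both follow the same timetable. A single family of transformations does this for polynomially many tags.

### 1.3 Further Related Work

Several of our tools have precedents. Fixing a color bit by bit under a potential function appears in [BKM20, GK21], and recursive reduction of the color space appears in [Kuh20]. Processing nodes in an order and in its reverse is the idea behind the two-sweep algorithms in [BEK14, FK24]. Comparing labels at their first difference goes back to Cole and Vishkin [CV86], and separating them by polynomials to Linial [Lin92]. Section 4 combines the degree halving of [FHK16] with the hashing of [FK26]. Fuchs and Kuhn [FK23] already observed that sufficiently good list coloring on undirected graphs would speed up $(\Delta+1)$-coloring.

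On the lower bound side, a recent paper [BBD+26] rules out $f(\Delta)=o(\log\Delta/\log\log\Delta)$. As a function of $n$ alone, $(\Delta+1)$-coloring takes $\tilde O(\log^{5/3}n)$ rounds in LOCAL [GG24].

### 1.4 Roadmap

Section 2 introduces questionnaires and turns them into coloring algorithms. Section 3 constructs the questionnaire for Theorem 1.2. Section 4 proves Theorem 1.3, and Section 5 treats arbdefective coloring. Section 6 discusses what remains open. One calculation is deferred to Appendix A.

## 2 Basic Setup and the Quadratic Bound

We write $y_+=\max\{y,0\}$. Input colors are integers $\psi\in\{0,\dots,m-1\}$.

### 2.1 Questionnaires

Fix integers $K\ge k$. A *word* is a pair $w=(x,c)$, consisting of a *tag* $x\in\{0,1\}^{K-k}$ and a *color* $c\in\{0,1\}^k$.

A *questionnaire with $T$ rounds* assigns to each input color a complete binary decision tree of depth $K$. The inner vertices of the tree are binary questions about the word, and different words reach different leaves. Thus every question halves the set of remaining words. Every question also carries a round number in $\{1,\dots,T\}$, and these numbers never decrease along a path from the root.

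A node walks down the tree of its input color and broadcasts each answer in the specified round. Its answers determine its word. The questionnaire is globally known.

A *hypothesis* is a symmetric set $\mathcal H$ of pairs of words. Consider two nodes $v,u$ and a question that $v$ answers in round $t$. Call a pair $(w,w')\in\mathcal H$ *possible* if

- $w$ fits all previous answers of $v$, and
- $w'$ fits all answers that $u$ gave before round $t$.

The question is *forced under $\mathcal H$* if there is a possible pair and all possible pairs give the same answer to it. Node $v$ can determine this before answering.

The questionnaire has *gain $g$* with hypotheses $\mathcal H_1,\dots,\mathcal H_P$ if the following holds. Whenever two nodes with different input colors end with words of the same color, this pair of words lies in some $\mathcal H_p$ under which one of the two nodes met at least $g$ forced questions.

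**Lemma 2.1 (From Gain to Coloring).** *Suppose that there is a questionnaire with $T$ rounds, $P$ hypotheses and gain $g$. Let a properly $m$-colored graph have nonempty lists $L_v\subseteq\{0,1\}^k$. In $T+1$ rounds, the nodes can choose colors from their lists and orient the monochromatic edges so that each $v$ has outdegree at most*
$$P\,2^{k-g}\deg(v)/|L_v|.$$

*Proof.* The nodes first exchange their input colors. Node $v$ keeps a *stake* for every pair of a neighbor $u$ and a hypothesis $\mathcal H_p$. All stakes start at $1$. If a question is forced under $\mathcal H_p$ with respect to $u$, the corresponding stake doubles when $v$ gives the forced answer and becomes $0$ when it gives the other one. On other questions this stake is unchanged.

Let $\Phi$ be the sum of the stakes of $v$. Among the words that fit its answers so far, let $\rho$ be the fraction whose color lies in $L_v$. Let $\Phi_a$ and $\rho_a$ be the values that would result from the next answer being $a\in\{0,1\}$. Then
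$$\Phi=(\Phi_0+\Phi_1)/2\qquad\text{and}\qquad\rho=(\rho_0+\rho_1)/2.$$
If $\rho>0$, some answer $a$ therefore satisfies $\rho_a>0$ and $\Phi_a/\rho_a\le\Phi/\rho$. Node $v$ gives that answer.

Initially, $\Phi/\rho=P\deg(v)2^k/|L_v|$. At the end one word remains, so $\rho=1$. Hence the color of $v$ is in $L_v$, and $\Phi\le P\deg(v)2^k/|L_v|$.

Consider a monochromatic edge $uv$. Its pair of words lies in some $\mathcal H_p$ under which one endpoint, say $v$, met at least $g$ forced questions. Orient the edge away from $v$, using the input colors to decide if both endpoints qualify. The actual pair of words was possible at every question, so $v$ gave every forced answer. Its stake for $(u,\mathcal H_p)$ is thus at least $2^g$. The outdegree of $v$ is therefore at most $\Phi/2^g$. $\square$

### 2.2 Fair Races

Assume that $m\le2^{\mu k}$ and $k\ge2$. Fix a prime $H$ with $k<H\le2k$, and put
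$$\lambda=1+\mu k/\log k=o(k).$$

**Lemma 2.2 (Races).** *There are maps $h_0,\dots,h_{k-1}$ from the integers in $[0,2^{\mu k})$ to $\{0,\dots,H-1\}$ with the following property. For all $a\ne a'$ and every interval $I$ of indices, $h_i(a)>h_i(a')$ holds for at least $|I|/2-\lambda$ indices $i\in I$.*

*Proof.* Let $f_a\in\mathbb F_H[y]$ have the base-$H$ digits of $a$ as its coefficients. Its degree is at most $\mu k/\log k$. Identify $\mathbb F_H$ with $\{0,\dots,H-1\}$, and set
$$h_{2i}(a)=f_a(i),\qquad h_{2i+1}(a)=H-1-f_a(i).$$
The interval $I$ contains at least $|I|/2-1$ pairs $\{2i,2i+1\}$. At most $\mu k/\log k$ of them have $f_a(i)=f_{a'}(i)$. Each of the others contributes exactly one suitable index. $\square$

### 2.3 Warmup: Quadratically Many Colors

Take $K=k$, so that there is no tag. Reserve a window of $H$ rounds for each bit of the color. A node with input color $\psi$ announces bit $i$ in round $h_i(\psi)$ of the $i$-th window.

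Use the single hypothesis that the two colors are equal. A bit is forced whenever the neighbor has already announced it, so the gain is at least $k/2-\lambda$. Apply Lemma 2.1 with full lists. As soon as $2^{k/2-\lambda}>\Delta$, all outdegrees are zero and the coloring is proper. This gives $\Delta^{2+o(1)}$ colors, a weak form of Linial's bound. Our task is to raise the gain to almost $k$.

## 3 List Coloring with Little Slack

The goal of this section is the following lemma, from which Theorem 1.2 will follow.

**Lemma 3.1.** *Fix $\mu\ge1$ and an integer $N\ge120$. For $k$ divisible by $N$ and $m\le2^{\mu k}$, there is a questionnaire with $K=2k$ that has $N+1$ hypotheses, gain $(1-1/N-o(1))k$, and at most $2^{(\tau+6/N+o(1))k}$ rounds.*

### 3.1 Blocks, Levels and the Schedule

Set
$$s=k/N,\qquad q=\lfloor N/\sqrt{70}\rfloor,\qquad r=N-6q,\qquad b=2qs.$$
Since $N\ge120$, we have
$$70q^2\le N^2,\qquad 2q\le r\le3q,\qquad r\le\tau N+6.\tag{1}$$

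Split the tag into blocks $x_1,\dots,x_N$ of $s$ bits. We also read each block as an integer, with its most significant bit first. Split the color into $r$ blocks $x_{1-r},\dots,x_0$ of $s$ bits and three strings $A_1,A_2,A_3$ of $b$ bits. These three strings form the *twisted part*. Finally, write $x_{N+1}=\psi$ for the input color.

For two nodes with different input colors, their *level* is the least $\ell\in\{1,\dots,N+1\}$ at which their values $x_\ell$ differ. The node with the larger $x_\ell$ is *responsible*. The hypothesis $\mathcal H_\ell$ consists of all pairs of words that have the same color and the same blocks $x_1,\dots,x_{\ell-1}$.

Each block $x_i$ will *serve* a set $J_i$ of levels. For pairs at these levels, the responsible node announces every bit of $x_i$ second. The number of blocks that a level needs is governed by the function
$$d(y)=\begin{cases}r-y,&0<y\le r,\\ \min\{4q+y-r,\ N-y\},&r<y\le N.\end{cases}$$

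**Lemma 3.2 (Schedule).** *There are sets $J_i\subseteq\{1,\dots,N\}$, for $1-r\le i\le N$, such that*

1. *$|J_i|\le r$, and all elements of $J_i$ are larger than $i$;*
2. *each $\ell\in\{1,\dots,N\}$ belongs to at least $d(\ell)-1$ of the sets.*

We prove this in Section 3.4.

### 3.2 Algorithm

The questionnaire has two stages.

**Stage 1: the blocks.** The blocks are announced in the order $x_N,x_{N-1},\dots,x_{1-r}$. Each bit has its own window of rounds. For bit $p\in\{0,\dots,s-1\}$ of block $x_i$, a node forms the vector
$$(y_\ell)_{\ell=\max\{i,0\}+1}^{N+1},\qquad y_\ell=\begin{cases}x_\ell,&\ell\in J_i,\\ h_p(x_\ell),&\ell\notin J_i.\end{cases}$$
The window has one round for each possible vector, in lexicographic order. The node announces the bit in the round of its own vector. This vector depends only on the input color and on earlier answers. A window has at most $2^{rs}H^{N+1}$ rounds.

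**Stage 2: the twisted part.** Regard $A_1,A_2,A_3$ as elements of $R=\mathbb F_2[z]/(z^b)$. For a polynomial $X=\sum_i\xi_iz^i\in\mathbb F_2[z]$, define
$$Z(X)=\sum_{i\le j}\xi_i\xi_jz^{i+j}.$$
A node takes as its coefficients $\xi_0,\dots,\xi_{qs-1}$ the bits of the concatenation $x_{r+1}\cdots x_{r+q}$. Its questions are the coefficients of
$$B_1=A_1+XA_2+Z(X)A_3,\qquad B_2=A_2+XA_3,\qquad B_3=A_3,\tag{2}$$
computed in $R$. For every $X$, the map (2) is a bijection of $R^3$. So the $2k$ answers determine the word, as required.

The stage consists of $2^{rs}$ *epochs*, one for each value of $(x_1,\dots,x_r)$, in lexicographic order. A node speaks only in its own epoch. An epoch has $3b$ windows of $H$ rounds. They are used for the coefficients of $B_1$, then of $B_2$, then of $B_3$, each in order of increasing degree. A coefficient of $z^i$ is announced in round $h_i(\psi)$ of its window.

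### 3.3 Counting Forced Questions

Fix two nodes with different input colors whose words have the same color. Let $\ell$ be their level, let $v$ be the responsible node, and let $u$ be the other one. In this subsection, "forced" refers to questions of $v$ under $\mathcal H_\ell$.

**Lemma 3.3 (Blocks).** *Let $i<\ell$. If $\ell\in J_i$, then all $s$ questions of block $x_i$ are forced. Otherwise, at least $s/2-\lambda$ of them are forced.*

*Proof.* Under $\mathcal H_\ell$, the two nodes have the same block $x_i$. A bit of this block is therefore forced whenever $u$ announces it in an earlier round than $v$.

The vectors of the two nodes agree in all coordinates before $\ell$. If $\ell\in J_i$, then $v$ has the larger coordinate $y_\ell$ for every bit. Otherwise, Lemma 2.2 shows that it has the larger coordinate for at least $s/2-\lambda$ bits. $\square$

The next lemma is the algebraic core of the construction.

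**Lemma 3.4 (Twist).** *Let $X,X'\in\mathbb F_2[z]$ agree in all degrees below $e$. Suppose that the coefficient of $z^e$ is $1$ in $X$ and $0$ in $X'$, and put $Y=X+X'$. Then*
$$z^e\mid Z(X)+Z(X')\qquad\text{and}\qquad z^{2e+1}\mid YX+Z(X)+Z(X').$$

*Proof.* Write $X=W+V$ and $X'=W+U$, where $W$ is the common part of degree less than $e$. Then $V\equiv z^e$ and $U\equiv0$ modulo $z^{e+1}$, and $Y=U+V$.

All exponents in $W$ are smaller than those in $V$, so $Z(X)=Z(W)+WV+Z(V)$. Likewise, $Z(X')=Z(W)+WU+Z(U)$. Hence
$$Z(X)+Z(X')=WY+Z(U)+Z(V),$$
which is divisible by $z^e$. Adding $YX=YW+YV$ gives
$$YX+Z(X)+Z(X')=YV+Z(U)+Z(V).$$
Modulo $z^{2e+1}$, we have $YV\equiv z^{2e}$, $Z(V)\equiv z^{2e}$ and $Z(U)\equiv0$. Their sum is zero. $\square$

**Lemma 3.5 (Twisted Part).** *At least $sG(\ell)-3\lambda$ questions of Stage 2 are forced, where*
$$G(\ell)=\begin{cases}6q,&\ell\le r,\\ 4q-(\ell-r),&r<\ell\le r+q,\\ 3q,&\ell>r+q.\end{cases}$$

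*Proof.* Both tags have been announced before Stage 2. Every possible pair therefore has the actual tags, and its two words have a common twisted part $(A_1,A_2,A_3)$. The identities below hold for every possible pair. We use primes for the quantities of $u$.

*Case $\ell\le r$.* The epoch of $u$ precedes that of $v$, and the answers of $u$ determine $(A_1,A_2,A_3)$. All $3b=6qs$ questions of $v$ are forced.

*Case $\ell>r+q$.* The nodes share an epoch, and $X=X'$. They answer the same questions in the same windows. By Lemma 2.2, applied to each of the three series, $v$ is second at least $3b/2-3\lambda=3qs-3\lambda$ times.

*Case $r<\ell\le r+q$.* The nodes share an epoch. Since $v$ has the larger block $x_\ell$, the polynomials $X,X'$ satisfy the assumptions of Lemma 3.4 for some $e<(\ell-r)s$. From (2) we get
$$B_2+B_2'=YA_3\tag{3}$$
and
$$B_1+B_1'=YA_2+\big(Z(X)+Z(X')\big)A_3=YB_2+\big(YX+Z(X)+Z(X')\big)A_3.\tag{4}$$

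In $R$, the element $Y$ is $z^e$ times a unit. By Lemma 3.4, we can write $YX+Z(X)+Z(X')=z^{e+1}QY$ for some $Q\in R$ that depends only on the tags. Substituting (3) into (4) gives
$$B_1+B_1'=YB_2+z^{e+1}Q\,(B_2+B_2').\tag{5}$$

We now count the forced questions in each series.

- **Series $B_1$.** By (4) and Lemma 3.4, $B_1\equiv B_1'\pmod{z^e}$. Node $v$ is second on at least $e/2-\lambda$ of these $e$ coefficients, and those are forced.

- **Series $B_2$.** Let $i<b-e$, and compare the coefficients of $z^{e+i}$ in (5). The left side has already been announced. The right side is the coefficient of $z^i$ in $B_2$, plus a known linear combination of coefficients of $B_2$ and $B_2'$ of degree less than $i$. Those were announced in earlier windows. So all these $b-e$ questions are forced, whichever node speaks first within the window.

- **Series $B_3$.** By (3), the announced series $B_2$ and $B_2'$ determine $A_3$ modulo $z^{b-e}$. This forces $b-e$ questions. The remaining $e$ coefficients are common to both nodes, so at least $e/2-\lambda$ of them are forced as well.

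The total is at least $2b-e-2\lambda\ge s\big(4q-(\ell-r)\big)-2\lambda$. $\square$

### 3.4 Existence of the Schedule

We need the following inequality, which is proved in Appendix A.

**Lemma 3.6.** *For every $t\in[-r,N]$,*
$$\int_0^N\big(d(y)-(y-t)_+\big)_+\,dy\le r(r+t).$$

*Proof of Lemma 3.2.* Put $d_\ell=(d(\ell)-1)_+$. Build a flow network with the following arcs:

- from the source to each block $i\in\{1-r,\dots,N\}$, with capacity $r$;
- from each block $i$ to each level $\ell\in\{1,\dots,N\}$ with $\ell>i$, with capacity $1$;
- from each level $\ell$ to the sink, with capacity $d_\ell$.

An integral flow of value $\sum_\ell d_\ell$ gives the required sets. By the max-flow min-cut theorem, it suffices to show that every cut has at least this capacity.

Consider a cut with $r+t$ blocks on the sink side, where $-r\le t\le N$. The source arcs of these blocks contribute $r(r+t)$. Level $\ell$ has arcs from $r+\ell-1$ blocks, and at least $(\ell-1-t)_+$ of those blocks are on the source side. On either side of the cut, level $\ell$ therefore contributes at least $\min\{d_\ell,(\ell-1-t)_+\}$. It remains to show that
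$$\sum_{\ell=1}^N\big(d(\ell)-1-(\ell-1-t)_+\big)_+\le r(r+t).\tag{6}$$

For $y\in(\ell-1,\ell]$, we have
$$d(\ell)\le d(y)+(\ell-y)\qquad\text{and}\qquad(\ell-1-t)_+\ge(y-t)_+-(y-\ell+1).$$
Thus the $\ell$-th summand in (6) is at most $\big(d(y)-(y-t)_+\big)_+$ throughout this interval. Integrating and applying Lemma 3.6 proves (6). $\square$

### 3.5 Proof of the Main Theorem

*Proof of Lemma 3.1.* The two stages take at most
$$2k\cdot2^{rs}H^{N+1}+3bH\,2^{rs}=2^{rs}k^{O(N)}$$
rounds. By (1), $rs\le(\tau+6/N)k$.

For the gain, take two nodes as in Section 3.3. Their pair of words lies in $\mathcal H_\ell$. There are $r+\ell-1$ blocks with index less than $\ell$.

Suppose first that $\ell\le N$. At least $d(\ell)-1$ of these blocks serve level $\ell$. By Lemmas 3.3 and 3.5, the responsible node has at least
$$\frac s2\big(r+\ell-1+d(\ell)-1\big)+sG(\ell)-O(N\lambda)$$
forced questions. Using $N=r+6q$, one checks in each of the three cases of $G$ that
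$$d(\ell)=2N-r-\ell-2G(\ell).$$
The count is therefore $(N-1)s-O(N\lambda)=(1-1/N-o(1))k$.

If $\ell=N+1$, the same lemmas give at least $\frac s2(r+N)+3qs-O(N\lambda)=k-o(k)$ forced questions. $\square$

*Proof of Theorem 1.2.* Choose an integer $N\ge\max\{120,7/\varepsilon\}$. Let $k$ be the least multiple of $N$ with $2^k\ge C$, and embed $\mathcal C$ in $\{0,1\}^k$. Then $2^k\le2^NC$ and $m\le2^{\mu k}$.

Apply Lemma 2.1 to the questionnaire of Lemma 3.1. For sufficiently large $C$, we have $T+1\le C^{\tau+\varepsilon}$ and $P\,2^{k-g}\le C^\varepsilon$. So for arbitrary nonempty lists, we obtain a choice of colors and an orientation of the monochromatic edges with
$$\mathrm{outdeg}(v)\le C^\varepsilon\deg(v)/|L_v|.\tag{7}$$
Under the assumption of the theorem, the right side is less than $1$. Hence no edge is monochromatic. A node broadcasts only its input color and its $2k$ answers. $\square$

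## 4 Application: $(\Delta+1)$-Coloring and $(deg+1)$-List Coloring

A coloring is *$\delta$-defective* if every node has at most $\delta$ neighbors of its own color. We use two known algorithms.

**Lemma 4.1 ([Lin92]; [Kuh09, BEK14]).** *Let a graph of maximum degree at most $\Delta$ have a proper $m$-coloring. Each of the following can be computed in $O(\log^* m)$ rounds with messages of $O(\log m)$ bits:*

1. *a proper $O(\Delta^2)$-coloring;*
2. *a $\delta$-defective $O((\Delta/\delta)^2)$-coloring, for any given $1\le\delta\le\Delta$.*

We also use the hashing step of [FK26], in the following simple form.

**Lemma 4.2.** *For every even $D\ge2$, there are $O(\log|\mathcal C|)$ maps $\mathcal C\to\{1,\dots,16D\}$ such that every set of $D$ colors has more than $D/2$ different images under one of them.*

*Proof.* A random map sends a fixed set of $D$ colors to at most $D/2$ values with probability at most
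$$\binom{16D}{D/2}32^{-D}\le(e/32)^{D/2}\le2^{-D}.$$
Take $\lceil\log|\mathcal C|\rceil+1$ independent maps, and apply a union bound over the at most $|\mathcal C|^D$ sets. $\square$

All nodes can find the same such family by exhaustive search, without communication.

*Proof of Theorem 1.3.* Compute a proper coloring with $m=O(\Delta^2)$ colors in $O(\log^* n)$ rounds. We may assume that $\varepsilon<1/4$. We may also assume that $\Delta$ exceeds any fixed constant, since otherwise we color the $m$ classes greedily.

Whenever a node takes a color, its neighbors delete that color from their lists. Every uncolored node thus always has more available colors than uncolored neighbors.

The algorithm runs in **phases**. Their parameter $D$ starts at the least power of two with $2D\ge\Delta$ and is halved after each phase. We continue while $D\ge\Delta^{1/8}$. A phase reduces the maximum degree of the uncolored graph from at most $2D$ to at most $D$, as follows.

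First compute a $D^{1-2\varepsilon}$-defective coloring of the uncolored graph with $O(D^{4\varepsilon})$ classes. Then go through all pairs consisting of a class and a map $\varphi$ from Lemma 4.2. For each pair, call an uncolored node of the class *active* if its current list satisfies $|\varphi(L_v)|>D/2$.

Apply Theorem 1.2 to the graph induced by the active nodes, with lists $\varphi(L_v)$ and $C=16D$. Its assumptions hold for large $\Delta$, because
$$m\le C^{17}\qquad\text{and}\qquad(16D)^\varepsilon D^{1-2\varepsilon}\le D/2.$$
Each active node takes a color from its current list that $\varphi$ maps to its output, and announces it. Adjacent active nodes have different outputs, so they take different colors.

Suppose that a node is uncolored after the phase and still has at least $D$ available colors. Some map $\varphi$ gives these colors more than $D/2$ images. Lists only shrink, so the node was active when $\varphi$ was tried on its class. It would then have been colored, a contradiction. Every uncolored node therefore has fewer than $D$ available colors, and hence fewer than $D$ uncolored neighbors.

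After the last phase, the uncolored graph has maximum degree $O(\Delta^{1/8})$. We compute a proper $O(\Delta^{1/4})$-coloring of it by Lemma 4.1, and let its classes choose from their lists in turn.

A phase takes $O(D^{\tau+5\varepsilon}\log|\mathcal C|+\log^*\Delta)$ rounds. Since $\tau>1/4$, the total is
$$O(\Delta^{\tau+5\varepsilon}\log|\mathcal C|+\log^* n).$$
Replacing $\varepsilon$ by $\varepsilon/5$ gives the stated runtime. All messages have $O(\log n+\log|\mathcal C|)$ bits. The bound for $(\Delta+1)$-coloring follows from $|\mathcal C|=\Delta+1$ and $\tau<0.283$. $\square$

## 5 Arbdefective (List) Coloring

In an arbdefective coloring, monochromatic edges are allowed, but they must be oriented with small outdegree. Inequality (7) gives such colorings in a time that does not depend on $\Delta$.

**Theorem 5.1 (Arbdefective List Coloring).** *Fix $\varepsilon>0$, let $C=|\mathcal C|$ be sufficiently large, and let all lists $L_v\subseteq\mathcal C$ be nonempty. In $O(C^{\tau+\varepsilon}+\log^* n)$ rounds, the nodes can choose colors from their lists and orient the monochromatic edges so that each $v$ has outdegree at most $2C^\varepsilon\Delta/|L_v|$.*

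*Proof.* By Lemma 4.1, compute a coloring $\psi$ with $O(C^2)$ colors and defect at most $\Delta/C$. If $\Delta<C$, use a proper coloring. Set aside the edges whose endpoints agree under $\psi$.

On the remaining graph, $\psi$ is a proper input coloring, so (7) applies with $\mu=3$. Orient the edges that were set aside by comparing identifiers. This adds at most $\Delta/C\le\Delta/|L_v|$ to the outdegree of $v$. $\square$

Taking $L_v=\{1,\dots,p\}$ for all $v$ gives the partition stated in Section 1.1.

## 6 Discussion

1. Theorem 1.1 starts from a given orientation. Here the responsibility for an edge is decided by the tags, and a node protects itself against all its neighbors until the tags are known. This is why Theorem 1.2 is stated in terms of degrees. It does not improve the list size for directed graphs of unbounded indegree.

2. If the twisted part is replaced by ordinary blocks, level $\ell$ needs about $N-\ell$ serving blocks. If each block serves $r$ levels, the cut condition at $t=N-2r$ then reads $N^2/2-r^2\le2r(N-r)$, up to lower-order terms. This requires $r/N\ge1-1/\sqrt2-o(1)$. Twisting is what takes the exponent below this value.

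3. We have not determined the truly local complexity of coloring. We prove no lower bound, and we see no reason to expect that $\tau$ is optimal.

- **Open Problem:** For $m=2^{O(k)}$, is there a questionnaire with gain $(1-o(1))k$, $2^{o(k)}$ hypotheses and $2^{o(k)}$ rounds? By Lemma 2.1 and the reduction in Section 4, it would give $f(\Delta)=\Delta^{o(1)}$.
- **Open Problem:** Prove or rule out a lower bound $f(\Delta)=\Delta^{\Omega(1)}$ for $(\Delta+1)$-coloring.

## A Detailed Calculation for Lemma 3.6

Recall that $N=r+6q$, $2q\le r\le3q$ and $70q^2\le N^2$. Let $I(t)$ be the integral in Lemma 3.6, and put $F(t)=I(t)-r(r+t)$. We must show that $F\le0$ on $[-r,N]$.

**Reduction to two points.** The function $I$ is Lipschitz. Almost everywhere, $I'(t)$ is the measure of the set
$$\{y\in(0,N]:t<y<t+d(y)\}.$$
The part of this set in $(0,r]$ has measure $(r-|t|)_+/2$. The part in $(r,N]$ is empty if $t\le r-4q$. Otherwise, it is the interval from $\max\{r,t\}$ to $(t+N)/2$.

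Hence $I'$ is nondecreasing on $[-r,0]$ with left limit $3q$ at $0$. It equals $3q$ on $[0,r]$, and it equals $(N-t)/2$ on $[r,N]$. It follows that $F$ is convex on $[-r,r]$, so its maximum there is at an endpoint. On $[r,N]$, its maximum is at
$$t^*=N-2r=6q-r\ge r.$$
It therefore suffices to check $t=-r$ and $t=t^*$.

**The point $t=-r$.** Since $4q\le2r$, we have $d(y)\le y+r$ for all $y$. Thus $I(-r)=0$ and $F(-r)=0$.

**The point $t=t^*$.** For $t^*<y\le6q$, we have $d(y)\ge r\ge y-t^*$. For $y>6q$, we have $d(y)<r<y-t^*$. Therefore $I(t^*)=\int_0^{6q}d(y)\,dy-r^2/2$. Splitting the integral at $r$ and $r+q$ gives
$$I(t^*)=\frac{r^2}2+\frac{9q^2}2+\frac{25q^2-r^2}2-\frac{r^2}2=17q^2-\frac{r^2}2.$$
Since $r(r+t^*)=6qr$, we conclude that
$$F(t^*)=17q^2-\frac{r^2}2-6qr=\frac{70q^2-(r+6q)^2}2=\frac{70q^2-N^2}2\le0.\qquad\square$$
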